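\documentclass[10pt]{article}
\usepackage{amsmath,amsthm,amsfonts,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{definition}{Definition}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{question}{Question}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\e}{\epsilon}
\newcommand{\E}{\mathbf{E}}
\newcommand{\Prob}{\mathbf{P}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\supp}{supp}

\title{Three-point means and Borel hyperfiniteness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let a countable amenable group act on a standard Borel space by Borel
automorphisms. We construct finite Borel subrelations $F_n$ of the orbit
relation such that every finite subset of an orbit meets at most three
classes of $F_n$, for all but finitely many $n$. With one class in place of
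three, this would be hyperfiniteness. The same construction characterizes
weighted hyperfinite graphs. Then we show that a countable Borel equivalence
relation is hyperfinite if and only if it is amenable and Borel bounded.
We do not settle Weiss's question on amenable actions, but this reduces it to
the boundedness problem of Boykin and Jackson.
\end{abstract}

\section{Introduction}

\noindent
{\bf Borel actions of amenable groups.}
Let $E$ be a countable Borel equivalence relation on a standard Borel space
$X$. A subrelation of $E$ is {\it finite} if all of its classes are finite, and
$E$ is {\it hyperfinite} if it is an increasing union of finite Borel
subrelations. Following \cite{JKL}, we call $E$ {\it amenable} if there are
probability measures $p^n_x$ on the classes $[x]_E$, Borel in $x$, such that
$$\lim_{n\to\infty}\|p^n_x-p^n_y\|_1=0\quad\mbox{whenever } xEy\,.$$
Hyperfinite relations are amenable, and so are the orbit relations of amenable
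groups. By the theorems of Ornstein and Weiss \cite{OW} and of Connes, Feldman
and Weiss \cite{CFW}, an amenable relation is hyperfinite off a null set, for
any Borel probability measure. Weiss \cite{W} asked whether the orbit relation
of a countable amenable group is hyperfinite on the whole space.

The answer is positive for groups of polynomial growth \cite{JKL}, and for
abelian \cite{GJ}, locally nilpotent \cite{SS} and polycyclic \cite{CJMST}
groups. It is also positive for Borel graphs of polynomial growth \cite{BY},
and of growth $\exp(O(r^{0.15}))$ \cite{GMRS}. These results rest on
bounded covers of controlled multiplicity, and this restricts the geometry of
the group. Under a uniform amenability assumption alone, Elek and Tim\'ar
\cite{ETu} obtained a randomized form of hyperfiniteness.

Observe that each of the following conditions is equivalent to the
hyperfiniteness of $E$ (for the first one, see \cite[Theorem 5.1]{DJK}).
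\begin{itemize}
\item The measures $p^n_x$ can be chosen to be concentrated on {\it one} point.
\item There are finite Borel subrelations $F_n$, not necessarily increasing,
such that each finite subset of an $E$-class meets only {\it one} class of
$F_n$ for all large $n$.
\end{itemize}
Our main theorem says that with three in place of one, both conditions hold for
every amenable group. The action need not be free, and no set is discarded.

\begin{theorem}\label{t1}
Let $E$ be the orbit relation of a Borel action of a countable amenable group
$\Gamma$ on $X$.
\begin{itemize}
\item[(a)] There are probability measures $p^n_x$, Borel in $x$, each
concentrated on at most three points of $\Gamma x$, such that for every
$g\in\Gamma$
$$\sup_{x\in X}\,\sum_{n=1}^\infty\|p^n_x-p^n_{gx}\|_1^2<\infty\,.$$
\item[(b)] There are finite Borel subrelations $F_n\subseteq E$ with the
following property. For every finite $S\subset\Gamma$ there is a constant $C_S$
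such that for every $x\in X$, the set $Sx$ meets more than three classes of
$F_n$ for at most $C_S$ values of $n$.
\end{itemize}
\end{theorem}

\vskip 0.2in
\noindent
{\bf Weighted hyperfinite graphs.}
Elek and Tim\'ar \cite{ET} call a connected graph $G$ of bounded degree
{\it weighted hyperfinite} if for each $\e>0$ there is a $K$ such that every
finite induced subgraph with nonnegative vertex weights can be broken into
components of size at most $K$, by deleting at most an $\e$ fraction of the
weight. They proved that finite asymptotic dimension implies this property, and
asked how it is related to Property A. The two are now known to be equivalent
\cite{Sako,Elek}.

A weighted hyperfinite graph may have infinite asymptotic dimension, as the
Cayley graphs of $\mathbb Z\wr\mathbb Z$ do. We show that it nevertheless
satisfies the condition for asymptotic dimension at most two, once each ball is
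allowed boundedly many exceptions.

\begin{theorem}\label{t2}
For a connected graph $G$ of bounded degree the following are equivalent.
\begin{itemize}
\item $G$ is weighted hyperfinite.
\item There are partitions $\mathcal P_1,\mathcal P_2,\dots$ of $V(G)$, each
into sets of uniformly bounded diameter, and constants $C_r$, such that every
ball of radius $r$ meets more than three parts of $\mathcal P_n$ for at most
$C_r$ values of $n$.
\end{itemize}
\end{theorem}

\vskip 0.2in
\noindent
{\bf Borel boundedness.}
For $f,h\in\N^\N$ we write $f\leq^*h$, respectively $f=^*h$, if the inequality,
respectively the equality, holds in all but finitely many coordinates.
Boykin and Jackson \cite{BJ} call $E$ {\it Borel bounded} if for every Borel map
$f:X\to\N^\N$ there is a Borel map $h:X\to\N^\N$ such that
\begin{itemize}
\item $f(x)\leq^*h(x)$ for all $x\in X$,
\item $h(x)=^*h(y)$ whenever $xEy$.
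\end{itemize}
This condition costs nothing in the presence of a measure, since a constant $h$
works almost everywhere. It is an open problem whether every countable Borel
equivalence relation is Borel bounded. (Martin's conjecture implies that Turing
equivalence, which is not amenable, is a counterexample \cite{Th}.)
The next result is a Borel form of the Connes--Feldman--Weiss theorem. It shows
that domination of sequences is the only thing the measure is needed for.

\begin{theorem}\label{t3}
A countable Borel equivalence relation is hyperfinite if and only if it is
amenable and Borel bounded.
\end{theorem}

\noindent
Boykin and Jackson proved the corresponding statement for increasing unions of
hyperfinite relations. By Theorem \ref{t3}, a counterexample to Weiss's
question would also solve their problem. At the end of the paper we extend the
Ornstein--Weiss theorem from measures to all continuous submeasures.

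Let us describe the proof of Theorem \ref{t1}. We construct the maps $p^n$ one
after the other. After each step, we multiply the weight of an edge by the
exponential of a fixed multiple of the squared variation of the new map along
that edge. The point is that the new map can be chosen so that the operator
norm of the weighted graph grows arbitrarily little. Then all the weights stay
bounded, and this is part (a).

Several ingredients are borrowed. Making successive choices while controlling an
operator norm is in the spirit of Batson, Spielman and Srivastava \cite{BSS}.
Exhaustion by finite sets goes back to \cite{OW,CFW}, and we combine it with the
Transportation Problem, which was used in \cite{ET} for a different purpose.
Supports are reduced by a variant of the random projection of Federer and
Fleming \cite{FF}, in the mean square form known from the theory of harmonic
maps \cite{HL}. This is where the number three comes from: a tie among four
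numbers has codimension three, and $|v|^{-2}$ is locally integrable in $\R^3$.

\begin{question}
Can three be replaced by two in Theorem \ref{t1}\,?
\end{question}

\section{Fractionally hyperfinite graphs}

Fix a countable Borel equivalence relation $E$ on $X$. By a {\it graph} we mean
a Borel graph $G\subseteq E$ of bounded degree. Recall that every Borel graph of
bounded degree has a proper Borel coloring with finitely many colors
\cite{KST}. An equivalence relation {\it cuts} an edge if the endpoints of the
edge are inequivalent. The following is a variant of the strong hyperfiniteness
of \cite{Elek,ETu}.

\begin{definition}\label{d1}
A graph $G$ is {\em fractionally hyperfinite} if for every $\e>0$ the space $X$
splits into countably many $G$-invariant Borel sets, on each of which there are
finite Borel subrelations $P_1,\dots,P_M$ of $E$ such that every edge is cut by
at most $\e M$ of them.
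\end{definition}

Such relations are produced by a standard sampling argument.

\begin{lemma}\label{sampling}
Let $A_x\subset[x]_E\times\N$ be nonempty sets of uniformly bounded size, Borel
in $x$, such that the number of sets containing a given element is uniformly
bounded. Suppose that $|A_x\triangle A_y|\leq\e|A_x\cup A_y|$ for every edge $xy$
of $G$. Then there are finite Borel subrelations $P_1,\dots,P_M$ of $E$ such that
every edge is cut by at most $\e M$ of them, and $xP_iy$ implies
$A_x\cap A_y\neq\emptyset$.
\end{lemma}
\begin{proof}
Take a finite Borel coloring of $X\times\N$ that is injective on $A_x\cup A_y$
whenever $x$ and $y$ are equal or adjacent. For each linear order of the colors,
declare $x$ and $y$ equivalent if $A_x$ and $A_y$ have the same first element.
An edge $xy$ is cut only if the first element of $A_x\cup A_y$ lies in
$A_x\triangle A_y$. This happens for at most an $\e$ fraction of the orders.
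\end{proof}

In the rest of this section $G$ is fractionally hyperfinite. A {\it weight} is a
bounded, symmetric, nonnegative Borel function $W$ on the edges. Products and
exponentials of functions on the edges are always taken pointwise. We set
$$\|W\|=\sup_f\sum_{x,y}W(x,y)f(x)f(y)\,,$$
where the sum is over ordered adjacent pairs, and $f$ runs through the finitely
supported nonnegative functions with $\sum_xf(x)^2=1$. This norm is monotone and
subadditive, and $W(x,y)\leq\|W\|$ for every edge. If $B\geq0$ is a function on
the ordered edges, then the inequality of arithmetic and geometric means gives
\begin{equation}\label{schur}
B(x,y)B(y,x)\geq W(x,y)^2\mbox{ on all edges}
\quad\Longrightarrow\quad\|W\|\leq\sup_x\sum_yB(x,y)\,.
\end{equation}
A {\it tilt} is a positive Borel function $a$ on the ordered edges with
$a(x,y)a(y,x)=1$. The next lemma is a Borel converse of (\ref{schur}).

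\begin{lemma}\label{tilt}
Let $W$ be a weight, $Y\subseteq X$ a Borel set and $V:Y\to[0,\infty)$ a Borel
function. Suppose that
$$\sum_{x,y\in Y}W(x,y)f(x)f(y)+\sum_{x\in Y}V(x)f(x)^2\leq\lambda\sum_{x\in Y}f(x)^2$$
for all finitely supported $f\geq0$. Then for every $\eta>0$ there is a tilt $a$
on the edges inside $Y$ such that
$$V(x)+\sum_{y\in Y}W(x,y)a(x,y)\leq\lambda+\eta\quad\mbox{for all }x\in Y\,.$$
\end{lemma}
\begin{proof}
Choose $\e>0$ with $\e\sup_x\sum_yW(x,y)\leq\eta/2$, and work on one of the
invariant sets of Definition \ref{d1}. Let $C$ be a class of $P_i$ restricted to
$Y$, and let $H$ be the matrix on $C$ with diagonal $V$ and off-diagonal entries
$W$. It is symmetric and has nonnegative entries, so its norm is at most
$\lambda$. By the Neumann series, the vector $\psi=(\lambda+\eta/2-H)^{-1}\one$
is positive, and $H\psi\leq(\lambda+\eta/2)\psi$. Put
$a_i(x,y)=\psi(y)/\psi(x)$ inside the classes, and $a_i=1$ on the edges cut by
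$P_i$. Let $a$ be the geometric mean of $a_1,\dots,a_M$. It is a tilt, and it is
at most their arithmetic mean. Hence the expression to be estimated is at most
$\lambda+\eta/2+\e\sum_yW(x,y)$.
\end{proof}

A {\it cost} on a set $\Omega$ is a uniformly bounded family of functions
$\ell_{xy}:\Omega\times\Omega\to\R$, Borel in the edge $xy$, such that
$\ell_{xy}(\omega,\omega')=\ell_{yx}(\omega',\omega)$. For a map
$\omega:X\to\Omega$ we write $\ell[\omega](x,y)=\ell_{xy}(\omega(x),\omega(y))$.
The following proposition is our basic tool. It replaces one random choice,
shared by all the vertices, by a Borel choice. The loss is only of second order.

\begin{proposition}\label{choice}
Let $\ell$ be a cost on a finite set $\Omega$, and let $\bar\ell(x,y)$ be the
average of $\ell_{xy}(\omega,\omega)$ over $\omega\in\Omega$. Let $t\leq1/8$ be
a weight such that $|\ell_{xy}(\omega,\omega')-\bar\ell(x,y)|\leq t(x,y)$ for all
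$\omega,\omega'$. Then for every weight $W$ and $\delta>0$ there is a Borel map
$\omega:X\to\Omega$ with
$$\|We^{\ell[\omega]}\|\leq\|We^{\bar\ell+16t^2}\|+\delta\,.$$
\end{proposition}
\begin{proof}
Replacing $W$ by $We^{\bar\ell}$ and $\ell$ by $\ell-\bar\ell$, we may assume
that $\bar\ell=0$. Let $U=We^{16t^2}$ and $\lambda_0=\|U\|+\delta$, and fix
$\eta>0$ with $2\sqrt{\eta\lambda_0}<\delta$. We will define $\omega$ and a
function $B\geq 0$ such that
\begin{equation}\label{goal}
B(x,y)B(y,x)\geq W(x,y)^2e^{2\ell[\omega](x,y)}\quad\mbox{and}\quad
\sum_yB(x,y)\leq\lambda_0+2\delta\,.
\end{equation}
By (\ref{schur}), this gives the statement with $3\delta$ in place of $\delta$.

We remove vertices from $X$ in rounds $k=0,1,\dots$, and we define $\omega(x)$
and $B(x,\cdot)$ when $x$ is removed. Let $Y$ denote the current set of remaining
vertices. During round $k$ we have a fixed tilt $a$ on $G$ with
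\begin{equation}\label{load}
\sum_{y\in X}U(x,y)a(x,y)\leq\lambda_k:=\lambda_0-k\eta
\quad\mbox{for all }x\in Y\,.
\end{equation}
For $k=0$ and $Y=X$ it is given by Lemma \ref{tilt}. For $x\in Y$ put
$$V(x)=\sum_{y\notin Y}U(x,y)a(x,y)\,.$$
Call a nonempty finite connected set $C\subseteq Y$ {\it removable} if there are
an element $\omega_C\in\Omega$ and real numbers $z(x,y)$, indexed by the adjacent
pairs $x\in C$, $y\in Y$, such that
\begin{itemize}
\item $z(x,y)+z(y,x)\geq2\ell_{xy}(\omega_C,\omega_C)$ if $y\in C$,
\item $z(x,y)\geq2t(x,y)$ if $y\in Y\setminus C$,
\item $V(x)+\sum_{y\in Y}W(x,y)a(x,y)e^{z(x,y)}<\lambda_0+2\delta$ for all
$x\in C$.
\end{itemize}
Increasing the numbers $z(x,y)$ slightly, we can make them rational. So
removability is a Borel condition, and witnesses can be chosen in a Borel way.
When $C$ is removed, we set $\omega(x)=\omega_C$ for $x\in C$, and
$$B(x,y)=\begin{cases}W(x,y)a(x,y)e^{z(x,y)}&\mbox{if }y\in Y,\\
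U(x,y)a(x,y)&\mbox{if }y\notin Y,\end{cases}$$
where $Y$ is the remaining set just before the removal. The tilt of an edge will
never be changed after one of its endpoints is removed. Then (\ref{goal}) is
clear, except for an edge $xy$ where $x$ is removed before $y$. For such an edge
the product $B(x,y)B(y,x)$ is at least $WUe^{2t}\geq W^2e^{2t}$, which suffices
whatever $\omega(y)$ is.

A round goes as follows. Color the finite connected sets by countably many colors
in a Borel way, so that distinct sets of the same color are disjoint and
nonadjacent. (For the sets of a given size, this is a coloring of a Borel graph
of bounded degree.) Go through a sequence that lists each color infinitely often,
and at each step remove all the currently removable sets of the given color.
Whether $C$ is removable depends only on the part of $Y$ within distance one
from $C$, and this part stabilizes. Hence the set $Y$ left at the end of the
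round contains no removable set.

\medskip\noindent
{\it Claim:} At the end of round $k$, every finitely supported $f\geq0$ on $Y$
with $\sum f(x)^2=1$ satisfies
$$\sum_{x,y\in Y}U(x,y)f(x)f(y)+\sum_{x\in Y}V(x)f(x)^2\leq\lambda_k-2\eta\,.$$

Given the claim, Lemma \ref{tilt} lets us change $a$ inside $Y$ so that
(\ref{load}) holds for $k+1$. Once $\lambda_k-2\eta<0$, the claim forces $Y$ to
be empty. So it remains to prove the claim.

Suppose that $f$ violates it. For adjacent $x,y\in Y$ let
$$n(x,y)=f(x)^2U(x,y)a(x,y)\,,\qquad m(x,y)=\min\{n(x,y),n(y,x)\}\,.$$
Note that $\sqrt{n(x,y)n(y,x)}=U(x,y)f(x)f(y)$, and that
$\sum n(x,y)+\sum V(x)f(x)^2\leq\lambda_k$ by (\ref{load}). Hence, summing over
the unordered edges inside $Y$,
$$\sum\Big(\sqrt{n(x,y)}-\sqrt{n(y,x)}\Big)^2\leq2\eta\,,\qquad
\sum\Big(\sqrt{n(x,y)}+\sqrt{n(y,x)}\Big)^2\leq2\lambda_0\,.$$
By the Cauchy--Schwarz inequality,
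$\sum|n(x,y)-n(y,x)|\leq2\sqrt{\eta\lambda_0}<\delta$. Thus the numbers
$$b(x)=\delta f(x)^2-\sum_{y\in Y}\big(n(x,y)-m(x,y)\big)\,,\qquad x\in\supp f,$$
have a positive sum. Since $\bar\ell=0$, we can choose $\omega_0\in\Omega$ such
that $\sum_em_e\ell_e\leq0$, where $e$ runs through the unordered edges inside
$Y$ and $\ell_e=\ell_e(\omega_0,\omega_0)$. For $C\subseteq\supp f$ let
$\partial C$ be the set of edges between $C$ and $Y\setminus C$, and let
$$\Theta(C)=\sum_{e\subseteq C}2m_e\ell_e+\sum_{e\in\partial C}2m_et_e
-\sum_{x\in C}b(x)\,.$$
As $m$ vanishes on $\partial(\supp f)$, we have $\Theta(\supp f)<0$. Let $C$ be a
minimal set with $\Theta(C)<0$. It is nonempty, and it is connected because
$\Theta$ is additive over components. We show that $C$ is removable.

Consider the following Transportation Problem. Each edge $e\subseteq C$ has the
supply $m_e(4t_e-2\ell_e)\geq0$, to be divided between its two endpoints. Each
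$x\in C$ has the demand $\sum_{y\in Y}2m(x,y)t(x,y)-b(x)$. For $D\subseteq C$,
the total demand of $D$ minus the total supply of the edges meeting $D$ equals
$\Theta(C)-\Theta(C\setminus D)$. This is nonpositive by the minimality of $C$.
By the Max Flow Min Cut Theorem, the supplies can be divided so that every vertex
receives at least its demand.

Write the share of $x$ in the edge $xy$ as $m(x,y)(2t(x,y)-z(x,y))$. On the edges
$e\subseteq C$ with $m_e=0$ put $z=\ell_e$, and for $y\in Y\setminus C$ put
$z(x,y)=2t(x,y)$. Then the first two conditions of removability hold with
equality, for $\omega_C=\omega_0$. Moreover,
$$|z|\leq4t\leq\tfrac12\qquad\mbox{and}\qquad
\sum_{y\in Y}m(x,y)z(x,y)\leq b(x)\quad\mbox{for }x\in C\,.$$
Since $e^z\leq(1+z)e^{z^2}$ for $|z|\leq1/2$, we have $We^z\leq U(1+z)$. So by
(\ref{load}), for every $x\in C$
\begin{align*}
f(x)^2\Big(V(x)&+\sum_{y\in Y}W(x,y)a(x,y)e^{z(x,y)}\Big)
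\leq\lambda_kf(x)^2+\sum_{y\in Y}n(x,y)z(x,y)\\
&\leq\lambda_kf(x)^2+b(x)+\sum_{y\in Y}\big(n(x,y)-m(x,y)\big)
=(\lambda_k+\delta)f(x)^2\,.
\end{align*}
As $f>0$ on $C$, the set $C$ is removable. This contradiction proves the claim.
\end{proof}

If the cost is the square of a Lipschitz function, then the second order loss is
proportional to the cost itself. In particular, it is small on the edges where
the expected cost is small.

\begin{proposition}\label{gauss}
Let $\phi$ be a cost on $\R^d$ with values in $[0,1]$ such that
$$|\phi_{xy}(z,z')-\phi_{xy}(w,w')|\leq
\tfrac1{200}\max\{\|z-w\|_\infty,\|z'-w'\|_\infty\}\,.$$
Let $\psi(x,y)=\E[\phi_{xy}(Z,Z)^2]$, where $Z$ is a standard Gaussian vector in
$\R^d$. Then for every weight $W$ and $\delta>0$ there is a Borel map
$z:X\to\R^d$ with
$$\|We^{\phi[z]^2}\|\leq\|We^{1.1\psi}\|+\delta\,.$$
\end{proposition}
\begin{proof}
Let $n$ be large, $\gamma=n^{-1/2}$, $K=1/200$ and $\Omega=\{-\gamma,\gamma\}^d$.
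Let $S_j$ be the sum of $j$ independent uniform elements of $\Omega$. Omitting
the edge from the notation, set
$$\phi_j(z,z')=\big(\E[\phi(z+S_j,z'+S_j)^2]\big)^{1/2}\,,\qquad
c_j=1+\frac{j}{10n}\,,\qquad0\leq j\leq n\,.$$
By Minkowski's inequality, each $\phi_j$ is $K$-Lipschitz. Fix $1\leq j\leq n$
and a Borel map $z:X\to\R^d$, and consider the cost
$$\ell_{xy}(\omega,\omega')=c_{j-1}\,\phi_{j-1}(z(x)+\omega,z(y)+\omega')^2$$
on $\Omega$. Then $\bar\ell=c_{j-1}\phi_j[z]^2$. The values of $\phi_{j-1}$ that
occur here are within $2K\gamma$ of each other, hence of $\phi_j[z]$. So we can
use Proposition \ref{choice} with $t=8K\gamma(\phi_j[z]+K\gamma)\leq1/8$. Since
$$16t^2\leq2048K^2\gamma^2\big(\phi_j[z]^2+K^2\gamma^2\big)
\leq\frac{\phi_j[z]^2}{10n}+\frac1{n^2}\,,$$
we obtain a Borel map $\omega:X\to\Omega$ with
$$\big\|We^{c_{j-1}\phi_{j-1}[z+\omega]^2}\big\|\leq
e^{1/n^2}\big\|We^{c_j\phi_j[z]^2}\big\|+\frac1{n^2}\,.$$
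Start from $z=0$ and apply this for $j=n,\dots,1$. The final map $z$ satisfies
$$\|We^{\phi[z]^2}\|\leq
e^{1/n}\Big(\big\|We^{1.1\phi_n[0]^2}\big\|+\frac1n\Big)\,.$$
The functions $\phi_{xy}^2$ are uniformly bounded and uniformly Lipschitz. So by
the Central Limit Theorem, $\phi_n[0]^2\to\psi$ uniformly on the edges.
\end{proof}

\section{Three-point means}

We continue to work with a fractionally hyperfinite graph $G$. A {\it label} is
a pair $(i,v)\in\{1,\dots,k\}\times X$, and $i$ is its {\it color}. No constant
below depends on the number $k$. An {\it $m$-vector} is a nonnegative function on
the labels, with maximum $1$, whose support consists of at most $m$ labels, all
of distinct colors. The norm of such functions is always the maximum norm. An
{\it $m$-field} is a Borel map $\xi$ assigning an $m$-vector $\xi_x$ to each
$x\in X$. Its {\it energy} is the weight
$$\mathcal E_\xi(x,y)=\|\xi_x-\xi_y\|^2\leq1\,.$$

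First we show that supports can be reduced to three labels at the price of a
constant factor.

\begin{lemma}\label{reduce}
There are absolute constants $L\geq1$ and $\kappa_0>0$ with the following
property. Let $\xi$ be a $6$-field, let $W$ and $c\leq\kappa_0$ be weights, and
let $\delta>0$. Then there is a $3$-field $\xi'$ such that
\begin{itemize}
\item $\supp\xi'_x\subseteq\supp\xi_x$, and $\xi'_x=\xi_x$ whenever $\xi_x$ is a
$3$-vector,
\item $\|We^{c\,\mathcal E_{\xi'}}\|\leq\|We^{Lc\,\mathcal E_\xi}\|+\delta$.
\end{itemize}
\end{lemma}
\begin{proof}
It is enough to prove the same statement for passing from $m$-fields to
$(m-1)$-fields, where $m\in\{4,5,6\}$, with some constants $L_1\geq 1$ and
$\kappa_1$. Three applications then give the lemma with $L=L_1^3$ and
$\kappa_0=\kappa_1/L_1^2$.

We begin with a random operation on a single $m$-vector $u$. Let $r(u)$ be the
$m$-th largest value of $u$, which is $0$ if $u$ is an $(m-1)$-vector. Let $\Phi$
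be the standard normal distribution function. For $z\in\R^k$, obtain $v$ from $u$
by adding $r(u)\Phi(z_i)$ at each label of $\supp u$, where $i$ is the color of
the label. With a constant $A\geq1$ to be chosen later, put
$$D=D(u,z)=\max v-r(v)\,,\qquad
T_zu=\Big(1-\frac{\max v-v}{\max\{D,1/A\}}\Big)_+\,.$$
Since $\max v\geq\max\{D,1/A\}$, the function $T_zu$ is an $m$-vector supported
in $\supp u$. If $D\geq1/A$, then it is an $(m-1)$-vector. If $u$ is already an
$(m-1)$-vector, then $T_zu=u$.

The map $u\mapsto r(u)\one_{\supp u}$ is $1$-Lipschitz on $m$-vectors. Indeed,
$r$ is $1$-Lipschitz, and if some label is in $\supp u\setminus\supp u'$, then
$r(u)\leq\|u-u'\|$. Hence the functions $v,v'$ obtained from $(u,z)$ and
$(u',z')$ satisfy $\|v-v'\|\leq2\|u-u'\|+\|z-z'\|_\infty$. Also, for $p,p'\geq0$
and $s,s'>0$ we have
$$|(1-p/s)_+-(1-p'/s')_+|\leq\frac{|p-p'|+|s-s'|}{s}\,.$$
It follows that
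\begin{equation}\label{lip}
\|T_zu-T_{z'}u'\|\leq
\frac{8\|u-u'\|+4\|z-z'\|_\infty}{\max\{D(u,z),1/A\}}\,.
\end{equation}
Next, for a standard Gaussian vector $Z$ and any $s>0$,
\begin{equation}\label{tie}
\Prob[D(u,Z)\leq s]\leq(8s)^3\,.
\end{equation}
To see this, we may assume that $s<1/8$. If $r(u)<1/4$, then $r(v)<1/2$, and so
$D>1/2$. Otherwise $v$ has $m\geq4$ nonzero values, and they are independent and
uniform on intervals of length at least $1/4$. If $D\leq s$, then they are all
within $s$ of the first one, and (\ref{tie}) follows. Integrating, we get
$\E[D^{-2}]\leq192$.

Let $g(u,z)=\min\{1,(2-AD(u,z))_+\}$. This function is $1$ if $T_zu$ is not an
$(m-1)$-vector, and it is $0$ if $D\geq2/A$. For two $m$-vectors $u,u'$ write
$$\Delta=\|T_zu-T_{z'}u'\|\,,\qquad H=\max\{g(u,z),g(u',z')\}\,.$$
Taking $z=z'=Z$, we obtain from (\ref{lip}) and (\ref{tie}) an absolute constant
$C\geq1$, independent of $A$, such that
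$$\E[\Delta^2]\leq C\|u-u'\|^2\,,\qquad
\E[H^2\Delta^2]\leq\frac CA\|u-u'\|^2\,,\qquad\E[H^2]\leq\frac C{A^3}\,.$$
Set $L_1=A=4C$. Then
\begin{equation}\label{contract}
\E[(1+L_1H^2)\Delta^2]\leq\frac{L_1}2\|u-u'\|^2\,,\qquad\E[H^2]\leq\frac14\,.
\end{equation}
The functions $\Delta$ and $H$ are bounded by $1$, and they are Lipschitz in
$(z,z')$ for the maximum norm, with absolute constants. So there is an absolute
$\kappa_1>0$ such that for all $0\leq c\leq\kappa_1$ and $N\geq0$ the function
\begin{equation}\label{phi}
\phi=\sqrt c\,\Big((1+L_1H^2)\Delta^2+2^{-N}H^2\Big)^{1/2}
\end{equation}
is bounded by $1$ and is $1/200$-Lipschitz. Indeed, $\phi$ is $\sqrt c$ times the
Euclidean norm of the vector $(\Delta,\sqrt{L_1}H\Delta,2^{-N/2}H)$.

Now we prove the following by induction on $N$. For all $m$-fields $\xi$, all
weights $W$ and $c\leq\kappa_1$, and all $\delta>0$, there is an $(m-1)$-field
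$\xi'$ with $\supp\xi'_x\subseteq\supp\xi_x$, which agrees with $\xi$ wherever
$\xi_x$ is an $(m-1)$-vector, and which satisfies
\begin{equation}\label{ind}
\|We^{c\,\mathcal E_{\xi'}}\|\leq
\|We^{c(L_1\mathcal E_\xi+2^{-N})}\|+\delta\,.
\end{equation}
Taking $N$ large will finish the proof.

For $N=0$, delete a label of least value from each support of size $m$. Then
(\ref{ind}) holds because $\mathcal E_{\xi'}\leq1$. Assume the statement for $N$.
Apply Proposition \ref{gauss} to the cost (\ref{phi}), where $u=\xi_x$,
$u'=\xi_y$ and $c=c(x,y)$. By (\ref{contract}), we get a Borel map $z$ with
$$\|We^{\phi[z]^2}\|\leq\|We^{c(L_1\mathcal E_\xi+2^{-N-1})}\|+\delta/2\,.$$
Let $\zeta_x=T_{z(x)}\xi_x$. Let $\beta$ be the indicator function of the edges
that have an endpoint where $\zeta$ is not an $(m-1)$-vector. On these edges
$H=1$. Apply the induction hypothesis to $\zeta$, with $c\beta$ in place of $c$
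and $We^{c(1-\beta)\mathcal E_\zeta}$ in place of $W$. The resulting field $\xi'$
has $\mathcal E_{\xi'}=\mathcal E_\zeta$ wherever $\beta=0$. Therefore
$$\|We^{c\,\mathcal E_{\xi'}}\|\leq
\|We^{c(1-\beta)\mathcal E_\zeta+c\beta(L_1\mathcal E_\zeta+2^{-N})}\|+\delta/2
\leq\|We^{\phi[z]^2}\|+\delta/2\,.$$
This gives (\ref{ind}) for $N+1$.
\end{proof}

Next we merge two fields into one. The exact value $0.6$ below is not important.
What matters is that it is smaller than $1/\sqrt2$.

\begin{lemma}\label{merge}
There is an absolute constant $0<\kappa\leq1/8$ with the following property. Let
$\xi$ and $\zeta$ be $3$-fields that use disjoint sets of colors. Let $W$ be a
weight, $0\leq c\leq\kappa$ a number, and $\delta>0$. Then there is a $3$-field
$\chi$ such that $\supp\chi_x\subseteq\supp\xi_x\cup\supp\zeta_x$ and
$$\|We^{c\,\mathcal E_\chi}\|\leq
\|We^{0.6c(\mathcal E_\xi+\mathcal E_\zeta)}\|+\delta\,.$$
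\end{lemma}
\begin{proof}
For $\theta>0$ and $z\in\R$ let
$$\alpha(z)=\min\{1,(1+z/\theta)_+\}\,,\qquad
g(z)=\min\{1,(2-|z|/\theta)_+\}\,.$$
Then $u_x(z)=\alpha(z)\xi_x+\alpha(-z)\zeta_x$ is a $6$-vector, and it is a
$3$-vector unless $g(z)=1$. For a standard Gaussian variable $Z$, the quantity
$\E[(1+Lg(Z)^2)\alpha(Z)^2]$ tends to $1/2$ as $\theta\to0$. Fix $\theta$ so that
it is at most $0.54$. If $\kappa\leq\min\{\kappa_0,1/8\}$ is small enough, then
Proposition \ref{gauss} applies to the cost
$$\phi_{xy}(z,z')=
\sqrt c\,\big(1+L\max\{g(z),g(z')\}^2\big)^{1/2}\,\|u_x(z)-u_y(z')\|\,.$$
As the two sets of colors are disjoint,
$$\|u_x(z)-u_y(z)\|^2\leq
\alpha(z)^2\mathcal E_\xi(x,y)+\alpha(-z)^2\mathcal E_\zeta(x,y)\,.$$
Since $1.1\cdot0.54<0.6$, we get a Borel map $z:X\to\R$ with
$$\|We^{\phi[z]^2}\|\leq
\|We^{0.6c(\mathcal E_\xi+\mathcal E_\zeta)}\|+\delta/2\,.$$
Let $\sigma_x=u_x(z(x))$, and let $\beta$ be the indicator function of the edges
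that have an endpoint where $\sigma$ is not a $3$-vector. Apply Lemma
\ref{reduce} to $\sigma$ with the weights $We^{c(1-\beta)\mathcal E_\sigma}$ and
$c\beta$. The resulting $3$-field $\chi$ satisfies
\[\|We^{c\,\mathcal E_\chi}\|\leq
\|We^{c(1-\beta+L\beta)\mathcal E_\sigma}\|+\delta/2
\leq\|We^{\phi[z]^2}\|+\delta/2\,.\qedhere\]
\end{proof}

The {\it territory} of a label in a field $\xi$ is the set of points $x$ for
which the label is in $\supp\xi_x$. We say that $\xi$ is {\it finite} if the
territory of each label $(i,v)$ is a finite subset of $[v]_E$. In the next
proposition it is essential that $\kappa$, the constant of Lemma \ref{merge},
does not depend on $\delta$.

\begin{proposition}\label{step}
For every weight $W$ and $\delta>0$ there is a finite $3$-field $\xi$ with
$$\|We^{\kappa\mathcal E_\xi}\|\leq\|W\|+\delta\,.$$
\end{proposition}
\begin{proof}
Let $J$ be a large integer, $k=2^J$, $\tau=0.6^J\kappa$ and $\delta'=k^{-2}$.
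Apply Definition \ref{d1} with $\e=\tau$. The norm of a weight is the supremum of
its norms on the invariant sets. So we may work on one of these sets, with
relations $P_1,\dots,P_M$.

Define a cost on $\Omega=\{1,\dots,M\}$ by $\ell_{xy}(j,j')=0$ if $j=j'$ and
$xP_jy$, and $\ell_{xy}(j,j')=\tau$ otherwise. Then $\bar\ell\leq\tau^2$, and
Proposition \ref{choice} applies with $t=\tau$. A Borel map $\omega:X\to\Omega$
determines a finite Borel equivalence relation $Q$, where $xQy$ if
$\omega(x)=\omega(y)$ and $xP_{\omega(x)}y$. The function $\ell[\omega]$ is
$\tau$ on the edges cut by $Q$ and is $0$ elsewhere.

Apply Proposition \ref{choice} $k$ times, each time to the weight produced by the
previous application. This yields relations $Q_1,\dots,Q_k$. Let $\xi^i_x$ be the
indicator function of the label $(i,v)$, where $v$ is the least element of
$[x]_{Q_i}$ in a fixed Borel linear order of $X$. Then $\xi^1,\dots,\xi^k$ are
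finite $1$-fields, and
$$\Big\|W\exp\Big(\tau\sum_{i=1}^k\mathcal E_{\xi^i}\Big)\Big\|
\leq e^{17k\tau^2}\big(\|W\|+k\delta'\big)\,.$$

Place these fields at the leaves of the binary tree of depth $J$, and merge them
toward the root by Lemma \ref{merge}. At a node of depth $j$ we use
$c=0.6^j\kappa$, and we include the factors belonging to all the other current
fields in the weight. The field $\xi$ obtained at the root is a finite $3$-field,
and
$$\|We^{\kappa\mathcal E_\xi}\|\leq
e^{17k\tau^2}\big(\|W\|+k\delta'\big)+k\delta'\,.$$
Since $k\tau^2=0.72^J\kappa^2$, the right-hand side tends to $\|W\|$ as
$J\to\infty$.
\end{proof}

Note that every territory of this field is contained in a class of one of the
relations $P_1,\dots,P_M$. We can now prove the general form of Theorem \ref{t1}.

\begin{proposition}\label{main}
Suppose that $E$ is generated by the union of fractionally hyperfinite graphs
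$G_1\subseteq G_2\subseteq\cdots$. Then there are probability measures $p^n_x$ on
at most three points of $[x]_E$, Borel in $x$, and finite Borel subrelations
$F_n\subseteq E$, such that for suitable constants $K_m$ and $K_{m,r}$:
\begin{itemize}
\item $\sum_n\|p^n_x-p^n_y\|_1^2\leq K_m$ for every edge $xy$ of $G_m$,
\item every ball of radius $r$ in $G_m$ meets more than three classes of $F_n$
for at most $K_{m,r}$ values of $n$.
\end{itemize}
\end{proposition}
\begin{proof}
Let $d_n\geq1$ bound the degrees of $G_n$, and let $w_n=2^{-n}/d_n$. Then
$\|w_n\one_{G_n}\|\leq2^{-n}$. Start with $W_0=0$. Given a weight $W_{n-1}$
supported on $G_{n-1}$, apply Proposition \ref{step} to the graph $G_n$. We get a
finite $3$-field $\xi^n$ such that the weight
$$W_n=(W_{n-1}+w_n\one_{G_n})\,e^{\kappa\mathcal E_{\xi^n}}$$
satisfies $\|W_n\|\leq\|W_{n-1}\|+2\cdot2^{-n}$. Thus $\|W_n\|\leq2$ for all $n$.
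If $xy$ is an edge of $G_m$ and $N\geq m$, then
$$w_m\exp\Big(\kappa\sum_{n=m}^N\|\xi^n_x-\xi^n_y\|^2\Big)\leq W_N(x,y)\leq2\,.$$
Consequently,
\begin{equation}\label{sum}
\sum_{n=1}^\infty\|\xi^n_x-\xi^n_y\|^2\leq m+\frac1\kappa\log\frac2{w_m}\,.
\end{equation}

Normalize $\xi^n_x$ to a probability measure, and let $p^n_x$ be its image under
the map $(i,v)\mapsto v$. Then
$\|p^n_x-p^n_y\|_1\leq2\|\xi^n_x-\xi^n_y\|_1\leq12\|\xi^n_x-\xi^n_y\|$, and the
first statement follows.

Let $\pi_n(x)$ be the label of least color at which $\xi^n_x$ equals $1$, and let
$xF_ny$ if $\pi_n(x)=\pi_n(y)$. Each class lies in a territory, so $F_n$ is a
finite Borel subrelation of $E$. If $\|\xi^n_x-\xi^n_y\|<1$, then
$\pi_n(y)\in\supp\xi^n_x$. So if a ball centered at $x$ meets more than three
classes of $F_n$, then it contains a point $y$ with $\|\xi^n_x-\xi^n_y\|=1$. By
(\ref{sum}) and the triangle inequality, the number of such pairs $(n,y)$ is
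bounded in terms of $m$ and $r$.
\end{proof}

\noindent
{\bf Proof of Theorem \ref{t1}.}
Let $S_1\subseteq S_2\subseteq\cdots$ be finite symmetric sets that exhaust
$\Gamma$. Let $G_m$ join $x$ to $sx$ for all $s\in S_m$ with $sx\neq x$. For a
nonempty finite set $F\subset\Gamma$ put
$$A_x=\big\{(v,j):1\leq j\leq|\{g\in F:gx=v\}|\big\}\,.$$
Then $|A_x|=|F|$, every pair lies in at most $|F|$ of these sets, and
$|A_x\triangle A_{sx}|\leq|F\triangle Fs|$. Choosing $F$ from a right F\o lner
sequence, we see from Lemma \ref{sampling} that $G_m$ is fractionally
hyperfinite. Now apply Proposition \ref{main}. \qed

\section{Weighted hyperfinite graphs}

{\bf Proof of Theorem \ref{t2}.}
Let $G$ be weighted hyperfinite. By \cite{Sako,Elek}, it has Property A. That is,
for every $\e>0$ there are $R>0$ and probability measures $q_x$ on the balls
$B_R(x)$, such that $\|q_x-q_y\|_1\leq\e$ for adjacent $x,y$. For $N$ large, the
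sets
$$A_x=\{(v,j):1\leq j\leq Nq_x(v)\}$$
satisfy the assumptions of Lemma \ref{sampling} with $2\e$ in place of $\e$. Here
$X=V(G)$, and $E$ has a single class. So $G$ is fractionally hyperfinite, and the
classes of the relations $P_i$ have diameter at most $2R$.

Apply Proposition \ref{main} with $G_m=G$ for all $m$, and let $\mathcal P_n$
consist of the classes of $F_n$. By the note after Proposition \ref{step}, the
parts of each $\mathcal P_n$ have uniformly bounded diameter.

For the converse, let $\e>0$ and choose integers $r>1+8/\e$ and $N>2C_r/\e$.
Consider a finite induced subgraph with nonnegative vertex weights of total
weight $1$. For some $n\leq N$, the vertices $x$ whose ball $B_r(x)$ in $G$ meets
more than three parts of $\mathcal P_n$ have total weight at most $\e/2$. Delete
them.

Enumerate the parts of $\mathcal P_n$, and let $\rho_j(x)$ be the least index of
a part that meets $B_j(x)$. For a remaining vertex $x$, the nonincreasing
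sequence $\rho_0(x),\dots,\rho_r(x)$ takes at most three values. So
$\rho_{j-1}(x)\neq\rho_{j+1}(x)$ for at most four $j\in\{1,\dots,r-1\}$. Hence
for some $j$ the vertices with this property have total weight at most $\e/2$.
Delete them as well.

If $x$ remains and $y$ is a neighbor of $x$, then
$\rho_{j+1}(x)\leq\rho_j(y)\leq\rho_{j-1}(x)$, so $\rho_j(y)=\rho_j(x)$. Thus
every remaining component lies in the $r$-neighborhood of one part of
$\mathcal P_n$. Since $n\leq N$, its size is bounded in terms of $\e$ alone. \qed

\section{The Proof of Theorem \ref{t3}}

We will use two known results on countable Borel equivalence relations.
\begin{itemize}
\item If $R\subseteq E$ is a hyperfinite Borel subrelation and every $E$-class
contains only finitely many $R$-classes, then $E$ is hyperfinite
\cite[Proposition 1.3]{JKL}.
\item Hyperfinite relations are Borel bounded. If a Borel bounded relation is an
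increasing union of hyperfinite Borel subrelations, then it is hyperfinite
\cite{BJ}.
\end{itemize}
In particular, a hyperfinite relation is amenable and Borel bounded, and only the
converse needs a proof.

By the Feldman--Moore theorem \cite{FM}, $E$ is the union of the graphs of Borel
involutions $\gamma_1=\mathrm{id},\gamma_2,\gamma_3,\dots$ Write
$N_k(x)=\{\gamma_1x,\dots,\gamma_kx\}$. First we use boundedness to make
amenability uniform.

\begin{lemma}\label{uniform}
If $E$ is amenable and Borel bounded, then it is generated by an increasing union
of fractionally hyperfinite graphs.
\end{lemma}
\begin{proof}
Let the measures $p^n_x$ witness amenability. Let $f(x)(k)$ be the least
$q\geq 1$ such that
\begin{itemize}
\item $\|p^n_x-p^n_y\|_1\leq1/k$ for all $n\geq q$ and $y\in N_k(x)$,
\item $p^k_x(N_q(x))\geq1-1/k$.
\end{itemize}
Let $h$ be given by Borel boundedness, and let $X_m$ be the set of points $x$
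with $f(x)(k)\leq h(x)(k)$ for all $k\geq m$. Join distinct points $x,y\in X_m$
in $G_m$ if $y\in N_m(x)$ and $h(x)(k)=h(y)(k)$ for all $k\geq m$. These graphs
increase, and any two distinct equivalent points are adjacent in one of them.

Fix $m$ and $k\geq\max\{m,3\}$. There are no edges of $G_m$ at the points outside
$X_m$. On $X_m$, the numbers $n=\max\{k,h(x)(k)\}$ and $q=h(x)(n)$ are constant
along the edges of $G_m$. So they split $X_m$ into countably many invariant Borel
sets. On such a set let
$$A_x=\{(v,j):v\in N_q(x),\ 1\leq j\leq kq\,p^n_x(v)\}\,.$$
Then $|A_x|\leq kq$, and every pair lies in at most $q$ of these sets.
Restricting $p^n_x$ to $N_q(x)$ and rounding it down to multiples of $1/(kq)$
removes a mass of at most $2/k$. Hence $|A_x|\geq(k-2)q$, and
$|A_x\triangle A_y|\leq5q$ for every edge $xy$. As $k$ was arbitrary, Lemma
\ref{sampling} shows that $G_m$ is fractionally hyperfinite.
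\end{proof}

The next lemma adapts the argument of \cite{CJMST} by which finite Borel
asymptotic dimension gives hyperfiniteness.

\begin{lemma}\label{index}
Let $F_n\subseteq E$ be finite Borel subrelations such that every finite subset
of an $E$-class meets at most three classes of $F_n$ for all large $n$. Then
there is a Borel map $f:X\to\N^\N$ with the following property. Let
$E'\subseteq E$ be a Borel equivalence relation on a Borel set $X'$. If there is
an $E'$-invariant Borel map $h:X'\to\N^\N$ with $f(x)\leq^*h(x)$ for all
$x\in X'$, then $E'$ is hyperfinite.
\end{lemma}
\begin{proof}
For each finite increasing sequence $\sigma$ of positive integers we define a
finite Borel subrelation $R_\sigma\subseteq E$. Let $s_\sigma(x)$ denote the
least element of $[x]_{R_\sigma}$ in a fixed Borel linear order. For the empty
sequence, $R_\sigma$ is equality. If $\sigma'$ is $\sigma$ followed by $n$, let
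$$xR_{\sigma'}y\quad\Longleftrightarrow\quad s_\sigma(x)\,F_n\,s_\sigma(y)\,.$$
Then $R_\sigma\subseteq R_{\sigma'}$. Let $f(x)(k)$ be the least $q$ such that
$s_\sigma(N_k(x))$ meets at most three classes of $F_n$, for all $n\geq q$ and
all of the finitely many $\sigma$ with entries at most $k$.

Given $E'$ and $h$, put $n_1=1$ and $n_{j+1}=\max\{n_j+1,h(x)(n_j)\}$. These
numbers depend only on the $E'$-class of $x$. Let $xR_jy$ if $xE'y$ and
$xR_{(n_1,\dots,n_j)}y$. The relations $R_j$ are finite, Borel and increasing, so
their union $R$ is hyperfinite.

Take any four points of $[x]_{E'}$. For large $j$ they lie in $N_{n_j}(x)$, and
$n_{j+1}\geq f(x)(n_j)$. Then two of them are $R_{j+1}$-equivalent. So each
$E'$-class contains at most three $R$-classes, and $E'$ is hyperfinite.
\end{proof}

Now let $E$ be amenable and Borel bounded. By Lemma \ref{uniform} and Proposition
\ref{main}, the assumption of Lemma \ref{index} holds. Let $f$ be the map of that
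lemma, and let $h$ be the map obtained from $f$ by Borel boundedness. Define
$$xE_my\quad\Longleftrightarrow\quad
xEy\ \mbox{ and }\ h(x)(k)=h(y)(k)\ \mbox{ for all }k\geq m\,.$$
Replacing the coordinates of $h$ below $m$ by $1$, we get an $E_m$-invariant map
that eventually dominates $f$. Hence each $E_m$ is hyperfinite. Since $E$ is
Borel bounded and is the increasing union of the relations $E_m$, it is
hyperfinite. This ends the proof of Theorem \ref{t3}. \qed

\vskip 0.2in
\noindent
Finally, let us record what follows without any boundedness assumption. Let $E$
be the orbit relation of a Borel action of a countable amenable group. By Theorem
\ref{t1} and Lemma \ref{index}, there is a single Borel map $f:X\to\N^\N$ such
that $E$ is hyperfinite on each of the sets
$$X_h=\{x\in X:f(x)\leq^*h\}\,,\qquad h\in\N^\N\,.$$
A {\it continuous submeasure} is a finite, nonnegative, monotone and subadditive
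function $\nu$ on the Borel sets, such that $\nu(B_n)\to0$ whenever the sets
$B_n$ decrease to the empty set. It is automatically countably subadditive. Given
such a $\nu$, choose $h(k)$ so that $\nu(\{x:f(x)(k)>h(k)\})\leq2^{-k}$. Then
$\nu(X\setminus X_h)=0$. Hence {\it $E$ is hyperfinite off a null set of any
continuous submeasure}. For measures this is the Ornstein--Weiss theorem. It also
covers the submeasures constructed by Talagrand \cite{Tal}, whose null sets are
not those of any measure.

\end{document}
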